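# Parallel Reachability on All Digraphs: Almost-linear Work and $n^{0.122}$ Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\varepsilon>0$, we give a randomized parallel algorithm for single-source reachability on digraphs with $n$ vertices and $m$ edges that uses $O(mn^{\varepsilon})$ work and $O(n^{0.122})$ depth. On sparse digraphs, the best known depth with almost-linear work was $n^{1/2+o(1)}$. Algorithms that add shortcut edges and then run a breadth-first search cannot go below $n^{2/9-O(\varepsilon)}$. Our algorithm adds no edges and uses no matrix multiplication. It also gives faster streaming and distributed algorithms.

## 1 Introduction

In single-source reachability, we are given a digraph $G=(V,E)$ with $n$ vertices and $m\ge n$ edges, together with a source $s$, and must list the vertices that $s$ can reach. Breadth-first search (BFS) does this in linear time, but it may need $\Omega(n)$ consecutive steps however many processors are available.

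A parallel algorithm is measured by its *work*, the total number of operations, and its *depth*, the length of its longest chain of dependent operations. The central question about parallel reachability is how small the depth can be when the work is close to $m$. On sparse digraphs the best bound has been about $\sqrt n$ since 2019. We reduce it below $n^{1/8}$ on every digraph.

### 1.1 Prior Work and Background

**Background on Parallel Reachability.** A *shortcut set* is a set of extra edges that preserves reachability and lets every reachable pair be joined by a short path. The standard approach, going back to [UY91], is to compute such a set and then run BFS. With $\tilde O(m)$ work, Fineman [Fin18] obtained depth $\tilde O(n^{2/3})$, and Jambulapati, Liu and Sidford [JLS19] obtained $n^{1/2+o(1)}$.

Ashvinkumar, Bernstein, Probst Gutenberg and Saranurak [ABGS26] improved the depth to $(n^{\omega+o(1)}/m)^{1/(2\omega-2)}$, where $\omega$ is the matrix multiplication exponent. This is again $n^{1/2+o(1)}$ when $m=O(n)$, and they pose the sparse case as an open problem. Their bound was extended to shortest paths in [HLMT26]. At the other end of the tradeoff, Kogan and Parter [KP26] achieve polylogarithmic depth with $\tilde O(T^{\omega/2})$ work, where $T$ is the size of the transitive closure.

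**Limits of Shortcut Sets.** Following Hesse [Hes03], a sequence of works produced digraphs in which $O(m^{1+\varepsilon})$ shortcuts cannot reduce the diameter below $n^{2/9-O(\varepsilon)}$ [HXX25]; see [BFH+26] for this formulation. If new vertices may also be added, a lower bound of $n^{1/56-O(\varepsilon)}$ holds [BFH+26].

**Background on Streaming and Distributed Reachability.** The best streaming algorithm with $\tilde O(n)$ space makes $n^{1/3+o(1)}$ passes [HLMT26]. In the CONGEST model on a network of diameter $D$, the best bound is $\tilde O(\sqrt n+n^{1/3+o(1)}D^{2/3})$ rounds [JLS19]. This essentially meets the $\tilde\Omega(\sqrt n+D)$ lower bound [DHK+12] for $D\le n^{1/4}$.

### 1.2 Our Results

**Theorem 1 (Parallel Reachability).** *For every fixed $\varepsilon>0$, there is a randomized parallel algorithm with $O(mn^\varepsilon)$ work and $O(n^{0.122})$ depth that, given a digraph $G$ and a source $s$, outputs with high probability the vertices reachable from $s$. It also outputs the strongly connected components of $G$ in topological order.*

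| | Work | Depth when $m=O(n)$ |
|---|---|---|
| [Fin18] | $\tilde O(m)$ | $\tilde O(n^{2/3})$ |
| [JLS19], [ABGS26] | $\tilde O(m)$ | $n^{1/2+o(1)}$ |
| Theorem 1 | $O(mn^\varepsilon)$ | $O(n^{0.122})$ |

The exponent is below the $2/9$ barrier for shortcut sets. Even with the recently announced bound $\omega\le 9/4$ [OAI26], the depth of [ABGS26] is smaller than ours only when $m>n^{1.94}$. Our work bound is almost-linear rather than $\tilde O(m)$, and the hidden constants are very large.

The algorithm reads the graph in a restricted way, so it transfers to other models.

**Theorem 2 (Streaming).** *For every fixed $\varepsilon>0$, the problems in Theorem 1 can be solved with high probability in $O(n^{1+\varepsilon})$ space and $O(n^{0.122})$ passes over the edges.*

**Theorem 3 (Distributed Reachability).** *For every fixed $\varepsilon>0$, single-source reachability can be solved with high probability in $O(n^{1/2+\varepsilon}+Dn^{0.061})$ rounds of the CONGEST model.*

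Theorem 3 is within a factor $n^{\varepsilon+o(1)}$ of the lower bound for all $D\le n^{0.439}$.

**Related Techniques.** Several of our tools have precedents.

- Splitting a digraph by its reachability relations to random vertices comes from [Sch08, Fin18, JLS19]. Lemma 4.1 combines this with sampling in the style of Cohen [Coh97].
- Lemma 4.2 uses the duality between chains and antichains [Mir71]. Removing long chains is also the starting point of the shortcut sets of [KP22].
- Our reduction to DAGs adapts the directed low-diameter decomposition of [BNW22, ABC+24]. Such decompositions are used for related reductions in [HJS26].

### 1.3 Organization

Section 2 fixes notation and Section 3 gives an overview. Section 4 constructs the decomposition we use, and Section 5 shows how to search through a hierarchy of such decompositions. Section 6 solves reachability on DAGs. Section 7 handles general digraphs and proves Theorems 1–3. Section 8 lists open problems.

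## 2 Preliminaries

**Conventions.** The symbol $n$ always denotes the size of the original input, even inside recursive calls. "With high probability" (whp) means with probability $1-n^{-c}$, for a constant $c$ of our choice. There are polynomially many random steps and each uses fresh randomness, so we assume that all high-probability events occur.

**Access to the Graph.** We read edges only through *tests*. A test on a vertex $v$ asks whether $v$ has an in-neighbor (or an out-neighbor) in a set that has already been computed. Each vertex has an integer cost $1\le w(v)\le n^{O(1)}$, and a test on $v$ counts as $w(v)$ work and unit depth. To *scan* a set is to test all its vertices. We write $w(Z)$ for the total cost of a set $Z$.

**Intervals, Convex Sets and Queries.** Until Section 7, $G$ is a DAG on at most $n$ vertices, given with a topological order. Write $u\preceq v$ if $u$ reaches $v$. The sets of descendants and ancestors of $S$ are $\mathrm{Desc}(S)$ and $\mathrm{Anc}(S)$, and both include $S$. A set $R$ is *closed* if $\mathrm{Desc}(R)=R$.

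The *interval* $[u,v]$ is $\{z:u\preceq z\preceq v\}$. The *intervals of* $Z$ are those with $u,v\in Z$, and $Z$ is *convex* if it contains all of them.

A *query* on a convex set $Z$ specifies sources $S\subseteq Z$ and asks for $\mathrm{Desc}(S)\cap Z$ or for $\mathrm{Anc}(S)\cap Z$. By convexity this is a reachability problem in $G[Z]$. We describe only the first kind of query. The second is answered symmetrically by the same structures, using the fact that the complement of $\mathrm{Anc}(S)$ is closed.

**Layerings.** A *layering* of a convex set is a partition into *cells*, each with a layer number. We require that if $u\preceq v$ lie in different cells, then $u$ has the smaller layer number. Thus cells are convex, and no path joins two cells of the same layer. In particular, one query on the whole set can serve one query in each cell of a given layer.

A layering restricts to any convex subset. There are two ways to combine layerings with $r$ and $r'$ layers.

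- To *overlay* two layerings of the same set, intersect their cells and add their layer numbers. This gives at most $r+r'$ layers.
- To *nest* a layering inside each cell of another, order the layers lexicographically. This gives at most $rr'$ layers.

**Hubs and Shells.** Let $X$ be convex and let $H\subseteq X$ be a set of *hubs*. The *table* of $H$ records the ancestors and descendants in $X$ of every hub. It is computed by $2|H|$ queries.

Let $R$ be closed. A vertex is *decided* if it has an ancestor in $H\cap R$ or a descendant in $H\setminus R$. In the first case it lies in $R$, and in the second it does not. The undecided vertices form the *shell* of $R$.

**Observation 2.1.** *Let $Z\subseteq X$ be convex, let $S\subseteq Z$ and $R=\mathrm{Desc}(S)$, and let $U$ be the part of the shell in $Z$. Then $U$ is convex and contains no hub. Given the table, the query $S$ on $Z$ reduces to one query on $U$, using $\tilde O(|H||Z|+w(Z))$ work and polylogarithmic depth.*

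*Proof.* Every hub is decided. If $u\preceq z\preceq v$ and $z$ is decided, then so is $u$ or $v$. Hence $U$ is convex.

The table shows which hubs have an ancestor in $S$, and therefore which vertices are decided and how. A path from $S$ to $U$ either starts in $U$ or enters $U$ from a decided vertex of $R\cap Z$. So one scan finds the sources for the query on $U$. ∎

Let $\mu$ be a weight function, and make each vertex $v$ a hub independently with probability $\min\{1,C\mu(v)\log n/\tau\}$. Then whp every interval of weight at least $\tau$ contains a hub, since there are at most $n^2$ intervals. Consequently, *every interval of every shell has weight less than $\tau$*. A fixed set of weight at most $y$, where $y\ge\tau$, receives $O((y/\tau)\log n)$ hubs whp.

**Bootstrapping.** To build a structure that answers queries on $Z$, we will need to make queries on $Z$. For this, split $Z$ into its earlier and later halves in topological order. Both are convex, so we build the same kind of structure on each, recursively. Singletons need no structure.

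A query on $Z$ is then answered by a query on the first half, a scan, and a query on the second half. Our work bounds for queries are sums over vertices, so this costs as much as a query to the finished structure, up to a constant factor. The recursion multiplies the building costs by $O(\log n)$.

## 3 High-Level Overview

### 3.1 Summary of Prior Work

The algorithm of [JLS19] searches from random pivots, adds shortcuts to and from them, and groups the vertices by their relations to the pivots. It then recurses on the groups. The analysis in [ABGS26] shows that once a path has been split into $g$ pieces, a typical piece has a factor $g^2$ fewer relevant vertices. That paper stops the recursion early by computing transitive closures.

In both algorithms, the whole decomposition is chosen without looking at the source. Ours depends on the source at every stage.

### 3.2 Summary of Our Main Result

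We alternate two operations on a convex set $X$, and ignore factors of $n^{o(1)}$ in this overview.

**Pruning.** Given the table of $K$ random hubs, a query reduces to its shell. The shell has small intervals, so it breaks into pieces of size $|X|/K$ at almost no cost in depth (Lemma 4.1). The price is the $K$ queries that fill the table. Pruning therefore divides the size by $K$ and multiplies the work by $K$.

**Cutting.** We find a layering with $g$ layers such that, whatever the sources are, only a $1/g$ fraction of $X$ lies in large cells that need a recursive call (Lemma 4.2). A query sweeps through the layers. Because so few large cells are called, we can chop them into pieces of size $|X|/g^2$ without lengthening the sweep. Cutting therefore divides the size by $g^2$, multiplies the depth by $g$, and divides the work by $g$.

**Combining the Two.** Suppose we have depth $n^\delta$ and work $n^\sigma$ per edge, and we hope to handle sets of size $n^{q\delta+p\sigma}$. Here $1/q$ is the final depth exponent and $p$ is an exchange rate.

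A cut with $g=n^\gamma$ lowers the exponent we can handle by $(q-p)\gamma$, but lowers the size exponent by only $2\gamma$. However, the tables inside the cells can all be built before the sweep begins, using the old budget. The difference between the two budgets pays for $n^\kappa$ hubs, where $\kappa=(q-p)\gamma/p$. So we need

$$2\gamma+\kappa\ \ge\ (q-p)\gamma .$$

During the recursion $\sigma$ moves up and down, and we keep it in range by letting $p$ depend on $\sigma$. The inequality is then needed for all $p$, and it already fails at $q=6$, $p=2.5$.

**Overlaying Two Cuts.** To go further, we want the shell to have small total size, in addition to small pieces. Cut $X$ into $n^j$ layers. The large cells that meet a shell make up an $n^{-j}$ fraction of $X$, and the table identifies them before any sweep. The small cells do not depend on the query, so we equip them once with denser hubs.

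The difficulty is that a path may alternate between small and large cells $n^j$ times. Paying for these alternations in depth would cancel the gain. But the shell is about to be cut anyway, and overlaying two layerings only *adds* their numbers of layers. So the alternations come for free.

This adds $pj$ to the left side of the inequality. In the critical range we can afford $j=\gamma/(p-1)$, which allows $q=8.2$.

## 4 Cutting a DAG

### 4.1 From Small Intervals to Small Cells

**Lemma 4.1.** *Using $O(\log^2n)$ parallel queries on a convex set $Z$, we can find a layering of $Z$ with $O(\log^2 n)$ layers that has the following property whp. For every nonnegative weight function, each cell weighs at most four times as much as the heaviest interval of $Z$.*

*Proof.* For each $i=0,\dots,\lceil\log n\rceil$, draw $\Theta(\log n)$ sets $P\subseteq Z$, each containing every vertex independently with probability $2^{-i}$. For each $P$, record two bits at $v$: whether $v\in\mathrm{Desc}(P)$, and whether $v\notin\mathrm{Anc}(P)$. Along a path, bits change only from 0 to 1. Let the cells be the classes of equal bit strings, and let the layer number be the number of ones.

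Write $A(v)=\mathrm{Anc}(v)\cap Z$. Take $u,v\in Z$, let $T=A(u)\cup A(v)$, and suppose that the symmetric difference of $A(u)$ and $A(v)$ is at least half of $T$. Consider the $i$ with $1/(2|T|)<2^{-i}\le1/|T|$. With probability at least $1/(4e)$, a set $P$ drawn at this rate meets $T$ in exactly one vertex, which lies in the symmetric difference. Then $u$ and $v$ receive different bits.

So whp any $u,v$ in the same cell satisfy $|A(u)\cap A(v)|\ge|A(u)|/2$. The same holds for descendants.

Fix a cell and a vertex $u$ in it. Choose an ancestor $a$ and a descendant $a'$ of $u$ in $Z$, uniformly and independently. Each vertex of the cell lies in $[a,a']$ with probability at least $1/4$. Hence some interval contains a quarter of the cell's weight. ∎

### 4.2 A Layering in Which Few Cells Meet the Shell

Let $\eta=(\log n)^{C\sqrt{\log n}}$ for a sufficiently large constant $C$. Note that $\eta=n^{o(1)}$.

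**Lemma 4.2 (Cut).** *Let $Z$ be convex, let $\mu$ be a positive weight function with $\mu(Z)=1$, and let $1\le g\le K\le n$. We can compute at most $K\eta$ hubs, their table, and a layering of $Z$ with at most $g\eta$ layers, such that whp the following holds. Call a cell* small *if its weight is at most $1/K$, and* large *otherwise. For every closed set $R$, the large cells that meet the shell of $R$ have total weight at most $\eta/g$.*

*The computation uses at most $K\eta$ queries on $Z$ in at most $\eta$ parallel batches, plus $(K\eta)^3|Z|$ work and $(K\eta)^3$ depth.*

We may round $g$ up to an integer. Put $\lambda=2^{\sqrt{\log n}}$.

> **Cut.** Start with $Z$ as a single cell, and call it *live*. For $i=0,1,\dots$, while $\lambda^{-i}>1/K$:
>
> 1. Sample hubs $H_i$ that meet every interval of weight at least $\lambda^{-i-1}/4$, and compute their table.
> 2. A *pair* $(a,a')$ consists of distinct hubs $a\preceq a'$ of $H_i$ in the same live cell. A *chain* is a sequence of pairs $(a_1,a_1'),(a_2,a_2'),\dots$ with $a_l'\preceq a_{l+1}$ for all $l$. Delete chains of $g$ pairs until none remains.
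> 3. Let $\varphi(v)$ be the largest length of a chain of remaining pairs whose last vertex is an ancestor of $v$, or 0 if there is none. Overlay the layering given by the level sets of $\varphi$. Parts of live cells stay live.
> 4. Split each live cell $c$ into three consecutive layers. The *bottom* consists of the vertices with no ancestor in $H_i\cap c$. The *core* consists of those with both an ancestor and a descendant in $H_i\cap c$. The *top* is the rest.
> 5. Split every bottom and every top by Lemma 4.1. The resulting cells are the new live cells.
>
> Output the layering and the hubs $\bigcup_iH_i$.

*Proof.* *Validity.* The function $\varphi$ is nondecreasing along paths and takes values in $\{0,\dots,g-1\}$, so step 3 gives a layering. In step 4, no path leads from the core or top to the bottom, or from the top to the core.

Bottoms and tops are convex and contain no hub of $H_i$, so their intervals weigh less than $\lambda^{-i-1}/4$. By Lemma 4.1, live cells weigh at most $\lambda^{-i}$ at the start of iteration $i$. The final live cells are therefore small, and every large cell is part of some core.

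*Few cores meet the shell.* In iteration $i$ there are $O(\lambda^{i+1}\log n)$ hubs, and each live cell contains $O(\lambda\log n)$ of them. So there are $O(\lambda^{i+2}\log^2n)$ pairs.

Call a pair $(a,a')$ *mixed* if $a\notin R$ and $a'\in R$. Since $R$ is closed, a chain contains at most one mixed pair. Hence only $O(\lambda^{i+2}\log^2n/g)$ mixed pairs are deleted.

Suppose the core of a cell $c$ contains a shell vertex $v$. Then $a\preceq v\preceq a'$ for some $a,a'\in H_i\cap c$. Since $v$ is undecided, $(a,a')$ is a mixed pair. Every remaining pair satisfies $\varphi(a')>\varphi(a)$, while $\varphi$ is constant on $c$. So this pair was deleted.

Different cells give different pairs, and each cell weighs at most $\lambda^{-i}$. The cores of iteration $i$ that meet the shell thus weigh $O(\lambda^2\log^2n/g)$ in total. There are $O(\sqrt{\log n})$ iterations, which gives the bound $\eta/g$.

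*Cost.* An iteration adds at most $g$ layers and then multiplies their number by $O(\log^2n)$. So there are at most $g\eta$ layers. Step 1 makes $O(K\lambda\log n)$ parallel queries, and step 5 makes $O(\log^2n)$ parallel queries per layer. Steps 2–4 use only the table. We run step 2 sequentially by repeatedly finding a longest chain, in time cubic in the number of pairs. ∎

## 5 Sweeping Through a Hierarchy of Cuts

Fix $\varepsilon>0$. A *budget* is a pair $(\delta,\sigma)$ of nonnegative reals. A computation on a set $Z$ is *within* $(\delta,\sigma)$ if it has

$$\text{depth } n^{\delta+\varepsilon+o(1)}\qquad\text{and}\qquad\text{work } w(Z)\,n^{\sigma+\varepsilon+o(1)}.$$

The next lemma cuts a set into about $n^\gamma$ layers and, at no extra cost, overlays $d$ layerings that were computed earlier. The case $d=0$ is a plain cut.

**Lemma 5.1 (Sweep).** *Fix constants $\gamma>0$, $d\ge0$ and $0<h_1<\dots<h_d\le\gamma$. Let $\delta\ge\gamma$, $\nu\ge2\gamma$ and $\sigma_1,\dots,\sigma_{d+1}\ge0$. Let $U$ be a convex set whose intervals have at most $n^\nu$ vertices.*

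*For each $k\le d$, let $\mathcal A_k$ be a layering of $U$ with $n^{h_k+o(1)}$ layers, some of whose cells are marked. The* type *of a vertex is the least $k$ for which its cell in $\mathcal A_k$ is marked, or $d+1$ if there is none. Let $U_k$ be the set of vertices of type $k$. Assume the following.*

1. *For $k\le d$, a query on any convex $Z\subseteq U_k$ contained in one cell of $\mathcal A_k$ can be answered within $(\delta-t,\sigma_k+t)$, for any $t\in[0,h_k]$.*
2. *On any convex $Z\subseteq U_{d+1}$ with $|Z|\le n^{\nu-2\gamma}$, we can build a structure within $(\delta,\sigma_{d+1})$ that answers queries within $(\delta-t,\sigma_{d+1}+t)$, for any $t\in[0,\gamma]$.*

*Then a query on $U$ can be answered with depth $n^{\delta+\varepsilon+o(1)}$ and work $n^{\varepsilon+o(1)}\sum_k w(U_k)\,n^{\sigma_k}$.*

*Proof.* Let $g=2^{\lceil\log^{2/3}n\rceil}$ and $K=2^{\lceil\log^{3/4}n\rceil}$, and define $\theta=o(1)$ by $K^\theta=g$. Both $\eta$ and $\log n$ are $g^{o(1)}$.

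Put $\ell_k=\lceil\log_g n^{h_k}\rceil$ for $k\le d$, and $\ell_{d+1}=\lceil\log_gn^\gamma\rceil+1$. We build a tree with $\ell_{d+1}$ levels, so a loss of $g^{o(1)}$ per level amounts to $n^{o(1)}$ overall. Write $w_k(Z)=w(Z\cap U_k)$ and $\rho(Z)=|Z\cap U_{d+1}|$.

*The tree.* The root is $U$. Its children, at level 0, are the cells given by Lemma 4.1. Each has at most $4n^\nu$ vertices.

Write the layer numbers of $\mathcal A_k$ with $\ell_k$ digits in a base of size $g^{1+o(1)}$. We maintain two invariants. The vertices of a level-$i$ node agree on the first $i$ digits, and a node at level $\ell_k$ lies in one cell of $\mathcal A_k$.

A node at level $\ell_k$ is a leaf if that cell is marked, and every node at level $\ell_{d+1}$ is a leaf. Thus a leaf at level $\ell_k$ contains only vertices of type $k$. Every other node $Z$, say at level $i$, is split as follows.

> **Split.**
>
> 1. Take those of the functions $\rho,w_1,\dots,w_{d+1}$ that are nonzero on $Z$, and scale each to have total 1 on $Z$. Let $\mu$ be their average. Apply Lemma 4.2 with $\mu$, $g$ and $K$.
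> 2. For each $k\le d$ with $\ell_k>i$, overlay the layering of $Z$ by digit $i+1$ of $\mathcal A_k$. If this is the last digit, use the cells of $\mathcal A_k$ as its cells.
> 3. Divide each resulting cell, in topological order, into as few consecutive *chunks* $Z'$ as possible subject to $\rho(Z')\le\lceil\rho(Z)/g^2\rceil$. The chunks are the children of $Z$.

Step 2 gives valid layerings because the earlier digits are constant on $Z$. After it there are $g^{1+o(1)}$ layers. By step 3, a leaf of type $d+1$ has at most $\lceil4n^\nu/g^{2\ell_{d+1}}\rceil\le n^{\nu-2\gamma}$ vertices. We equip it with the structure from assumption 2.

*Queries.* To answer a query at $Z$, first compute the shell for the hubs of step 1. This settles all cells that miss the shell.

Then go through the layers in order. In each layer, process the cells that meet the shell in parallel, and process the chunks of each cell one after another. For a chunk, scan for vertices with an already reached in-neighbor, add them to its sources, and call the corresponding child. All ancestors of the chunk that lie outside it have been settled by then, so the answer is correct.

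The root is handled in the same way, except that all its children are called.

*Few rounds.* For $f\in\{\rho,w_1,\dots,w_{d+1}\}$ and $c\subseteq Z$, we have $f(c)\le(d+2)\mu(c)f(Z)$. Since $K\ge(d+2)g^2$, a cell contained in a small cell of the cut is a single chunk.

Any cell $c$ has at most $\rho(c)g^2/\rho(Z)$ chunks beyond its first, and none if $\rho(Z)=0$. By Lemma 4.2, the cells that meet the shell have at most $(d+2)\eta g$ such extra chunks in total. Hence the children are called in $g^{1+o(1)}$ consecutive rounds.

*Little work.* The called children that lie in large cells have total $w_k$-weight at most $(d+2)\eta\, w_k(Z)/g$. Every other called child has $w_k$-weight at most $(d+2)w_k(Z)/K$. Since $K^\theta=g$,

$$\sum_{Z'\text{ called}}w_k(Z')^{1+\theta}\ \le\ \frac{w_k(Z)^{1+\theta}}{g^{1-o(1)}}.$$

Weights are polynomially bounded integers, so the exponent $\theta$ changes them by a factor of only $n^{o(1)}$. Iterating the inequality, a query started at a level-$i$ node $Z$ calls leaves of type $k$ of total cost at most $n^{o(1)}w_k(Z)/g^{\ell_k-i}$.

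*The cost of one query.* For a query started at level $i$, call the leaves of type $k$ with the largest permitted $t$ satisfying $n^t\le g^{\ell_k-i}$. Then $n^t=g^{\ell_k-i}/n^{o(1)}$.

A leaf call has depth $n^{\delta+\varepsilon+o(1)}/g^{\ell_k-i}$, and each level above it multiplies the depth by $g^{1+o(1)}$. In the work, the factor $n^t$ cancels against the saving just proved. The internal nodes themselves use $n^{o(1)}w(Z)$ work in total, and $n^{o(1)}$ depth each.

So the query has depth $n^{\delta+\varepsilon+o(1)}$ and work $n^{\varepsilon+o(1)}\sum_kw_k(Z)n^{\sigma_k}$. The same bounds hold at the root, which uses $O(\log^2n)$ rounds.

*The cost of building.* Splitting a node takes $n^{o(1)}$ queries on it, which we answer by bootstrapping. The halves of a level-$i$ node satisfy the invariants of level $i$, and we build trees below them in the same way.

Counting these auxiliary trees, each vertex belongs to $(\log n)^{O(\ell_{d+1})}=n^{o(1)}$ nodes. The same bound holds for the number of nodes that must be built one after another. Building the tree, including the structures at its leaves, therefore meets the stated bounds. We then make one query at the root. ∎

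## 6 Parallel Reachability on DAGs

### 6.1 The Potential and the Parameters

Let $q=8.2$, $\xi=\varepsilon/15$ and $\gamma=\xi/10^6$. Let $p(\sigma)$ equal 7 on $[0,\xi]$, decrease linearly to 0 on $[\xi,2\xi]$, and equal 0 afterwards. Define

$$F(\delta,\sigma)=q\delta+\int_0^\sigma p(y)\,dy .$$

We will show that a budget $b$ suffices for sets of size $n^{F(b)}$. Note that $F(\delta,\sigma)\le q\delta+14\xi$.

Fix a budget $b=(\delta,\sigma)$, and put $p=p(\sigma)$ and $x=q-p>0$. We compare $F$ with the affine function

$$\hat F(\delta',\sigma')=F(b)+q(\delta'-\delta)+p(\sigma'-\sigma)-\gamma/100 .$$

The function $p(\cdot)$ is $(7/\xi)$-Lipschitz. So whenever $|\sigma'-\sigma|\le30\gamma$,

$$F(\delta',\sigma')\ \ge\ \hat F(\delta',\sigma')+\gamma/200. \tag{1}$$

The remaining parameters depend on $p$.

- If $p\le1.3$ or $p\ge6.3$, set $j=0$ and $\kappa_0=\max\{0,x-1.99\}\,\gamma$.
- Otherwise set
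$$\kappa_0=\frac{x\gamma}{p},\qquad \kappa_1=\frac{x\gamma}{p-1},\qquad j=\min\Big\{\gamma,\ \frac{\kappa_1}{x},\ \frac{\kappa_1}{p}\Big\}.$$

Both $\kappa_0$ and $\kappa_1$ are at most $25\gamma$. They are positive only when $p<7$, which implies $\sigma>\xi$. So subtracting either of them from $\sigma$ leaves a valid budget.

**Lemma 6.1.** *We always have*

$$\kappa_0+pj\ge(x-1.99)\gamma\qquad\text{and}\qquad(p-1)\kappa_0\le1.99\gamma+pj. \tag{2}$$

*If $j>0$, then also*

$$\max\{j,\,0.3\gamma\}\le\kappa_0\le\kappa_1,\qquad(p-1)\kappa_1=p\kappa_0,\qquad\max\{p,x\}\,j\le\kappa_1. \tag{3}$$

*Proof.* Suppose $j=0$. The first inequality of (2) holds by definition. For the second, $\kappa_0=0$ if $p\ge6.3$, and $(p-1)\kappa_0\le0.3\cdot6.21\gamma<1.99\gamma$ if $p\le1.3$.

Suppose $j>0$. Both inequalities of (2) then say that $x(1-1/p)\le1.99+pj/\gamma$. We check this for each of the three candidates for $j$.

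- For $j=\gamma$, it reads $2p^2-7.21p+8.2\ge0$. This quadratic has negative discriminant.
- For $j=\gamma/(p-1)$, put $y=1/(p-1)$. It reads $1/y+3.99y+y^2\ge4.21$. Since $y^2\ge0.9y-0.2025$, the left side is at least $2\sqrt{4.89}-0.2025>4.22$.
- For $j=x\gamma/(p(p-1))$, it reads $x\big(1-\frac1p-\frac1{p-1}\big)\le1.99$. With $u=p-\frac12$, the left side is at most $(7.7-u)(1-2/u)\le9.7-2\sqrt{15.4}<1.86$.

For (3), we have $j\le\gamma\le\kappa_0$ if $p\le2$, and $j\le\kappa_1/p=\kappa_0/(p-1)\le\kappa_0$ if $p\ge2$. Also $x/p\ge1.9/6.3>0.3$. The other claims follow directly from the definitions. ∎

### 6.2 The Recursion

A budget $b'$ is *near* $b$ if each coordinate differs by at most $25\gamma$.

**Proposition 6.2.** *Let $\nu\le1$ and let $b=(\delta,\sigma)$ be a budget, with $p,x,j,\kappa_0,\kappa_1,\hat F$ defined from $b$ as above.*

**(A)** *If $\nu\le F(b)$, then a query on any convex set whose intervals have at most $n^\nu$ vertices can be answered within $b$, with no preprocessing.*

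**(B)** *Let $\kappa=\kappa_0$, or let $j>0$ and $\kappa=\kappa_1$. Suppose that*

$$\nu\le\hat F(b)-(p-1)\kappa+pj. \tag{4}$$

*Then on any convex $X$ with $|X|\le n^\nu$, we can build a structure within $b$ that answers queries within any budget $b'$ near $b$ satisfying*

$$\hat F(b')\ge\nu-\kappa-pj. \tag{5}$$

**(C)** *If $\nu\le F(b)-2\gamma$, then on any convex $X$ with $|X|\le n^\nu$, we can build a structure within $b$ that answers queries within $(\delta-t,\sigma+t)$, for any $0\le t\le\min\{\gamma,\delta\}$.*

*Proof.* We use induction on $\nu$ in steps of $0.3\gamma$, for all budgets at once. There are $O(1/\gamma)$ steps, so the $n^{o(1)}$ factors compound to $n^{o(1)}$.

*Base case.* If $\nu\le\varepsilon$, every path in the set has at most $n^\varepsilon$ vertices. BFS by $n^\varepsilon$ scans is within every budget.

Now let $\nu>\varepsilon=15\xi$. The hypothesis of each part gives $q\delta>\xi-14\gamma$, so $\delta>30\gamma$. Hence all budgets used below are valid, and the conditions of Lemma 5.1 on $\delta$ and $\nu$ hold. Any auxiliary step with depth $n^{100\gamma}$ and work $n^{100\gamma}$ per vertex fits within every budget. This covers all table lookups and the additional costs in Lemma 4.2.

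*Proof of (A).* Apply Lemma 5.1 with $d=0$ and $\sigma_1=\sigma$. Its second assumption is (C) for $\nu-2\gamma$.

*Proof of (B): the structure.* Put $d=0$ if $j=0$, and $d=2000$ otherwise. Let $h_0=0$ and $h_k=kj/d$ for $1\le k\le d$. In both cases $h_d=j$.

> **Build.**
>
> 1. Sample $O(n^\kappa\log n)$ hubs that meet every interval of $X$ with more than $n^{\nu-\kappa}$ vertices, and compute their table.
> 2. For $k=1,\dots,d$, apply Lemma 4.2 to $X$ with $g=n^{h_k}$, $K=2n^\kappa$ and $\mu(v)=\frac12\big(\frac1{|X|}+\frac{w(v)}{w(X)}\big)$. Call the layering $\mathcal A_k$ and mark its small cells. Let $H$ be the union of all hubs from steps 1 and 2.
> 3. In each marked cell $Y$, sample $O(n^{\kappa_1}\log n)$ further hubs that meet every interval of $Y$ with more than $n^{\nu-\kappa-\kappa_1}$ vertices. Compute their table in $Y$.

In step 2 we have $g\le K$ by (3). Each marked cell has at most $2|X|/K\le n^{\nu-\kappa}$ vertices, which justifies the number of hubs in step 3.

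*Proof of (B): queries.* Let $b'=(\delta',\sigma')$ be near $b$ and satisfy (5). By Observation 2.1, the query reduces to its shell $U$ with respect to $H$. The intervals of $U$ have at most $n^{\nu-\kappa}$ vertices.

Apply Lemma 5.1 to $U$ with size exponent $\nu-\kappa$ and depth parameter $\delta'$. Use the restrictions of $\mathcal A_1,\dots,\mathcal A_d$, and set

$$\sigma_k=\sigma'+h_{k-1}\qquad(1\le k\le d+1).$$

A vertex of type $k\ge2$ lies in a large cell of $\mathcal A_{k-1}$. That cell meets $U$, and so it also meets the shell defined by the hubs of that cut alone. Lemma 4.2 gives

$$w(U_k)\le w(X)\,n^{-h_{k-1}+o(1)},$$

and this is trivial for $k=1$. Therefore the conclusion of Lemma 5.1 is exactly that the query is within $b'$. It remains to check the two assumptions.

For assumption 2, inequalities (1) and (5) give

$$F(\delta',\sigma'+j)\ge\hat F(b')+pj\ge\nu-\kappa .$$

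So (C) applies with size exponent $\nu-\kappa-2\gamma$ and budget $(\delta',\sigma'+j)$.

For assumption 1, let $Z$ lie in a marked cell $Y$ of $\mathcal A_k$, and let $0\le t\le h_k$. Use the table of $Y$ to reduce the query on $Z$ to a shell. The intervals of this shell have at most $n^{\nu-\kappa-\kappa_1}$ vertices. Since $p(h_k-h_{k-1})\le7\gamma/2000<\gamma/200$, we obtain from (1), (5) and (3) that

$$\begin{aligned}
F(\delta'-t,\ \sigma_k+t)&\ge\hat F(b')+ph_{k-1}-xt+\gamma/200\\
&\ge\nu-\kappa-pj+(p-x)h_k\\
&\ge\nu-\kappa-\max\{p,x\}\,j\\
&\ge\nu-\kappa-\kappa_1 .
\end{aligned}$$

So (A), with this smaller size exponent, answers the query within $(\delta'-t,\sigma_k+t)$.

*Proof of (B): building.* Steps 1 and 2 make $n^{\kappa+o(1)}$ queries on $X$ in $n^{o(1)}$ batches. By (4), the budget $(\delta,\sigma-\kappa)$ satisfies (5). By bootstrapping and the query bound just proved, we can answer each of these queries within $(\delta,\sigma-\kappa)$. Together they are within $b$.

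Step 3 occurs only if $j>0$, in which case $\kappa\ge0.3\gamma$. On each marked cell, invoke (B) inductively with the same budget $b$, size exponent $\nu-\kappa$, and $\kappa_1$ in place of $\kappa$. This is allowed because (4) and (3) give

$$\nu-\kappa\ \le\ \hat F(b)-p\kappa+pj\ \le\ \hat F(b)-(p-1)\kappa_1+pj .$$

The same inequality shows that the resulting structure answers queries within $(\delta,\sigma-\kappa_1)$. The $n^{\kappa_1+o(1)}$ parallel queries that fill the table of a cell are therefore within $b$. The marked cells have total cost at most $d\cdot w(X)$, so step 3 is within $b$.

*Proof of (C).* Apply (B) with $\kappa=\kappa_0$. We have $\hat F(b)\ge\nu+1.99\gamma$, so (4) follows from the second inequality of (2). By the first inequality of (2),

$$\hat F(\delta-t,\sigma+t)=\hat F(b)-xt\ge\nu-(x-1.99)\gamma\ge\nu-\kappa_0-pj .$$

This is (5). ∎

Part (A) with $\nu=1$ and $b=(1/q,0)$ gives the following.

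**Corollary 6.3.** *For every fixed $\varepsilon>0$, a query on a topologically ordered DAG with at most $n$ vertices can be answered whp with depth $n^{1/8.2+\varepsilon+o(1)}$ and work $w(V)\,n^{\varepsilon+o(1)}$.*

## 7 General Digraphs and Other Models

**Lemma 7.1.** *In any digraph, reachability from $s$ and the strongly connected components in topological order can be computed whp within the bounds of Corollary 6.3.*

*Proof.* We maintain a linearly ordered partition of $V$ into *clusters*, each contained in a strongly connected component. Initially the clusters are singletons. An edge between two clusters is *forward* or *backward* according to the order.

The forward edges form an ordered DAG on the clusters. A test on a cluster is simulated by tests on its members, so we give it their total cost.

We describe a round that creates no backward edge and eliminates each existing one with probability at least $1/2$. After $O(\log n)$ rounds, whp no backward edge remains. The clusters are then the strongly connected components in topological order, and one more query solves reachability.

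*Random balls.* A round works recursively on a block $W$ of consecutive clusters, starting with all of them and stopping when $|W|\le1$. Inside $W$, give forward edges length 0 and backward edges length 1.

A *random ball* has an independent geometric radius with parameter $\pi=1/(C\log n)$. Whp all radii are at most some $r=O(\log^2n)$. Any union of out-balls, or of in-balls, of radii at most $r$ can be found with $r+1$ DAG queries and scans, by starting each center after a suitable delay.

Fix a list of centers, and consider the union of the random out-balls of any prefix of the list. The prefix may depend on the radii. A forward edge never leaves this union. A backward edge leaves it only if the first ball containing its tail misses its head. By memorylessness, this has probability at most $\pi$. The symmetric statement holds for edges entering a union of in-balls.

*Splitting a block.* Search to radius $r$, in both directions, from $O(\log n)$ uniformly sampled clusters. Whp this estimates the size of every radius-$r$ in-ball and out-ball to within $|W|/10$.

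Call a cluster *out-light* or *in-light* if the corresponding estimate is at most $0.6|W|$, and *heavy* if it is neither. Both balls of a heavy cluster contain more than half of $W$, so any two heavy clusters reach each other. At least one of the following cases applies.

- *At least a third of $W$ is heavy.* Let $B^+$ and $B^-$ be the unions of random out-balls and in-balls around the heavy clusters. Reorder $W$ as $W\setminus B^+$, then $B^+\cap B^-$, then $B^+\setminus B^-$. The middle part lies in one strongly connected component, so merge it into one cluster. Recurse on the other two parts.
- *At least a third of $W$ is out-light.* List the out-light clusters. By binary search, find the shortest prefix whose random out-balls have a union $B$ of size at least $|W|/10$. Then $|B|\le0.8|W|$. Reorder $W$ as $W\setminus B$, then $B$, and recurse on both parts.
- *At least a third of $W$ is in-light.* This case is symmetric.

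Each part keeps its internal order. The recursive calls have size at most $0.9|W|$, so there are $O(\log n)$ levels.

An edge points from a later part to an earlier one only if it leaves a union of out-balls or enters a union of in-balls. So no forward edge becomes backward. A backward edge survives the round with probability $O(\pi\log n)\le1/2$, for large enough $C$.

Blocks on the same level are disjoint and are processed in parallel. The whole procedure therefore costs polylogarithmically many applications of Corollary 6.3. ∎

Since $1/8.2<0.12196$, we may apply Lemma 7.1 below with a small enough $\varepsilon$ to absorb all lower-order terms.

*Proof of Theorem 1.* Take $w(v)=1+\deg(v)$, and store vertex sets as sorted arrays. A test on $v$ then takes $\tilde O(w(v))$ work and polylogarithmic depth, and $w(V)=O(m)$. ∎

*Proof of Theorem 2.* Take $w(v)=1$. All tests in one parallel step are answered in one pass. The space is bounded by the work, up to logarithmic factors. ∎

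*Proof of Theorem 3.* We use the standard skeleton reduction [UY91, Nan14, GU15]. The skeleton consists of $s$ and a random sample of vertices, and has $k=\tilde O(\sqrt n)$ vertices. Run pipelined BFS for $\sqrt n$ hops from all skeleton vertices, in both directions. This takes $\tilde O(\sqrt n+D)$ rounds.

Put an edge from one skeleton vertex to another if the first reaches the second within $\sqrt n$ hops. Each skeleton vertex now knows its in-neighbors and out-neighbors. Whp, a vertex is reachable from $s$ exactly when it is within $\sqrt n$ hops of a vertex reachable from $s$ in the skeleton.

Broadcast the skeleton's identifiers and the random bits needed for Lemma 7.1. Every node then simulates that algorithm on the skeleton, with $w=1$. Each test is answered by the vertex concerned, and the answers to $z$ parallel tests are broadcast in $O(z+D)$ rounds.

The total is $k^{1+\varepsilon+o(1)}+Dk^{1/8.2+\varepsilon+o(1)}$ rounds. For small enough $\varepsilon$, this is within the stated bound. ∎

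## 8 Open Problems

**Shortest Paths.** We do not obtain an algorithm for shortest paths. Lemma 4.2 relies on the fact that a closed set crosses each chain only once, whereas a distance function may change at every step of a chain. Can shortest paths be computed with the same work and depth?

**Smaller Depth and Work.** We do not expect the exponent $0.122$ to be optimal. Whether almost-linear work allows depth $n^{o(1)}$ is not resolved here. It would also be interesting to reduce the work in Theorem 1 to $\tilde O(m)$.
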